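\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Non-uniqueness for the mean curvature flow of graphs]{Dirichlet conditions at infinity and non-uniqueness for the mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $N\ge2$, a smooth entire graph over $\R^N$, even a bounded one, can have infinitely many smooth graphical evolutions by mean curvature. We also find the critical growth of the initial gradient: uniqueness holds for quadratic growth and can fail for every larger power. The proofs rely on explicit barriers, which allow data to be prescribed at infinity.
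\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{P}
\left\{\begin{aligned}
\partial_t u&=\sqrt{1+|\nabla u|^2}\ \operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}&&\text{in }\R^N\times(0,\infty),\\
u&=u_0&&\text{in }\R^N\times\{0\},
\end{aligned}\right.
\end{equation}
which describes an entire graph moving by mean curvature. Our standing hypothesis is

\medskip
{\bf H0.} $u_0$ is locally Lipschitz continuous in $\R^N$.
\medskip

Ecker and Huisken \cite{EH} proved in 1991 that under {\bf H0} a smooth solution exists for all positive times, whatever the growth of $u_0$. Whether it is unique is a long-standing question; see \cite{BBL1,BBBL,DS}. The answer is known to be positive when $N=1$ \cite{CK,BBL2}, and when $u_0$ is convex \cite{BBL1}, convex at infinity \cite{BCaL} or radial \cite{BChL,DS}. It is also positive among flows with bounded second fundamental form \cite{CY}, and among proper graphs with a suitable lower curvature bound \cite{DS}. For data with no special structure, the best result we know is that of Barles, Biton, Bourgoing and Ley \cite{BBBL}, which gives uniqueness when
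\begin{equation}\label{nu}
|\nabla u_0(x)|\le C(1+|x|)^\nu
\end{equation}
with $\nu<(1+\sqrt5)/2$. We are not aware of any example of non-uniqueness for \eqref{P}.

Much more is understood about the filtration equation
\begin{equation}\label{filt}
\rho\,\partial_tu=\Delta[G(u)].
\end{equation}
For $N\ge3$ and a radial density $\rho$, bounded solutions are unique if $\int^\infty r\rho(r)\,dr$ diverges. If the integral converges, conditions at infinity can be imposed \cite{Pu,GMP}. Punzo and Strani \cite{PS} treated the corresponding problem in bounded domains, with Dirichlet data depending on the boundary point. They impose the datum on the boundary of an approximating domain, and trap the approximating solutions between local barriers of the form
\begin{equation}\label{PSbar}
G^{-1}\big[\text{constant}\pm\text{penalization terms}\big].
\end{equation}
These bounds survive in the limit, so different boundary data produce different solutions with one initial datum.

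The equation in \eqref{P} can be written as
\[
\rho\,\partial_tu=\operatorname{div}(\rho\nabla u),\qquad \rho=(1+|\nabla u|^2)^{-1/2}.
\]
One may therefore ask whether a steep initial graph, that is, a rapidly decaying $\rho$, leaves room for data at infinity. We show that it does, so that \emph{uniqueness for \eqref{P} fails in every dimension $N\ge2$}. First, we construct a smooth bounded $u_0$ on $\R^2$ for which one can prescribe, as $y\to+\infty$, the curve shortening flow of any function $\varphi(x)$ such that

\medskip
{\bf H1.} $\varphi\in C^\infty(\R)$, $|\varphi|\le1$, and $\varphi'$ is bounded.
\medskip

\noindent Second, for each $k>1$ and a suitable $A=A(k)$, we prove non-uniqueness whenever

\medskip
{\bf H2.} $u_0\in C^\infty(\R^2)$ and, for $|x|\le1$ and $y$ large,

\quad{\bf i.} $u_0(x,y)\ge Ay$ \ if $\sin(xy^k)\ge\frac12$;

\quad{\bf ii.} $u_0(x,y)\le-Ay$ \ if $\sin(xy^k)\le-\frac12$.
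\medskip

\noindent An explicit example is $u_0(x,y)=y^2\sin(xy^2)$. Third, we prove uniqueness in all dimensions under the hypothesis

\medskip
{\bf H3.} there is a nondecreasing $\ell:[0,\infty)\to[1,\infty)$ such that

\quad{\bf i.} $|\nabla u_0(x)|\le\ell(|x|)(1+|x|^2)$ for a.e.\ $x\in\R^N$;

\quad{\bf ii.} $\int_1^\infty\frac{dr}{r\,\ell(r)}=\infty$.
\medskip

\noindent This is the divergence condition recalled for \eqref{filt}, applied to a lower bound for the initial density. The last two results show that, for $N\ge2$, \emph{condition \eqref{nu} guarantees uniqueness if and only if $\nu\le2$}.

Our existence proofs, like those of \cite{PS}, use approximation and barriers: we impose a datum far away and carry it inward. The mechanism that carries it is as follows. The subgraph of a rapidly oscillating function contains vertical plates whose thickness and spacing are of order $\e$. A bridge joining two adjacent plates has a rim of curvature of order $1/\e$, so it can travel along the gap at a speed of that order. If $\e$ decreases fast enough, bridges arrive from infinity in arbitrarily short time. When solved for the coordinate transversal to the plates, our barriers resemble \eqref{PSbar}, with $G(\theta)=-\log\cos\theta$ or $G(\theta)=\theta^2$. The main difficulty is that the plates erode as fast as the bridges travel, so the two kinds of barrier must protect each other.

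Several ingredients have precedents. Non-uniqueness caused by thin regions at infinity appears, for the level set flow of noncompact sets, in Ilmanen's work \cite{Il}. Alternating grim reapers serve as barriers for graphs in \cite{CM}, and our fronts resemble Nguyen's translating tridents \cite{Ng}. The uniqueness proof doubles the variables as in \cite{CIL,BBBL}, with the grim reaper as penalization, and ends with an iteration of T\"acklind type \cite{Ta}.

The paper is organized as follows. Section 2 contains the background and the statements. The existence of many solutions is proved in Section 3, and the uniqueness theorem in Section 4.

\section{Statement of the main results}

Throughout the paper we write:
\begin{itemize}
\item $\jb p:=\sqrt{1+|p|^2}$;
\item $B(p,r)$ for the \emph{closed} ball of centre $p$ and radius $r$, and $B_r:=B(0,r)$;
\item $G(\theta):=-\log\cos\theta$ for $|\theta|<\pi/2$, so that $G''=1+(G')^2$.
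\end{itemize}

\subsection{Mathematical background}

\begin{definition}
A \emph{solution} to \eqref{P} is a function $u\in C(\R^N\times[0,\infty))$ which is smooth for $t>0$ and satisfies \eqref{P} pointwise. It is a \emph{smooth solution} if $u\in C^\infty(\R^N\times[0,\infty))$. Solutions on $[0,T]$ are defined in the same way. No growth condition is imposed.
\end{definition}

If $u$ solves the equation, so does $-u$. We shall use three known facts.

\smallskip
{\bf F1} (comparison with shrinking spheres). If a ball of radius $r$ in $\R^{N+1}$ lies strictly on one side of the graph of a solution at time $t_0$, then so does the concentric ball of radius $\sqrt{r^2-2Nt}$ at time $t_0+t$, for $2Nt<r^2$. In particular $\inf u_0\le u\le\sup u_0$, and
\begin{equation}\label{height}
\min_{B(x,r)}u_0-r\le u(x,t)\le\max_{B(x,r)}u_0+r\qquad\text{if } r\ge\sqrt{2Nt}.
\end{equation}

{\bf F2} (\cite[Theorems 2.1 and 5.1]{EH}). Under {\bf H0} there is a solution such that
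\begin{equation}\label{grad}
\jb{\nabla u(x,t)}\le2\operatorname*{ess\,sup}_{B(x,3\sqrt{Nt})}\jb{\nabla u_0}\qquad(x\in\R^N,\ t>0).
\end{equation}
It is a smooth solution if $u_0$ is smooth. Every smooth solution satisfies \eqref{grad}.

\smallskip
{\bf F3} (compactness). If the initial data of a sequence of smooth solutions converge in $C^\infty_{loc}(\R^N)$, then a subsequence converges in $C^\infty_{loc}(\R^N\times[0,\infty))$ to a smooth solution. Indeed, by \eqref{height} and \eqref{grad}, the local estimates of \cite{LSU} for uniformly parabolic equations apply.

\subsection{Existence results}

In the next two theorems $N=2$, and points of the plane are denoted by $(x,y)$.

\begin{theorem}\label{T1}
There exists $u_0\in C^\infty(\R^2)$, with $|u_0|\le7$, having the following property. Let $\varphi$ satisfy {\bf H1}, and let $v(x,t)$ be the solution to \eqref{P} with $N=1$ and datum $\varphi$. Then there is a smooth solution $u$ to \eqref{P} such that $|u|\le7$ and, for all $0<\tau<T$,
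\begin{equation}\label{dir}
\lim_{y\to+\infty}u(x,y,t)=v(x,t)\quad\text{uniformly for } x\in\R,\ t\in[\tau,T].
\end{equation}
In particular, every constant in $[-1,1]$ can be prescribed as $y\to+\infty$.
\end{theorem}

\begin{theorem}\label{T2}
For every $k>1$ there is $A>0$ such that, under {\bf H2}, problem \eqref{P} has a continuum of smooth solutions. Two of them, $u^+$ and $u^-$, satisfy
\begin{equation}\label{pm}
\pm u^\pm(0,y,t)\ge y-1\qquad\text{for } 0<t\le T,\quad y\ge Ct^{-1/(k-1)},
\end{equation}
with suitable constants $C,T>0$.
\end{theorem}

\begin{remark}\label{R1}
Adding variables on which the functions do not depend gives examples for all $N\ge2$. The function $2Ay\sin(xy^k)$, cut off to $\{|x|\le2,\ y\ge1\}$, satisfies {\bf H2}, grows linearly, and satisfies \eqref{nu} with $\nu=k+1$. Thus uniqueness can fail for every $\nu>2$.
\end{remark}

\subsection{Uniqueness results}

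\begin{theorem}\label{T3}
Let $N\ge1$ and $T>0$, and assume {\bf H0} and {\bf H3}. Then problem \eqref{P} has exactly one solution on $[0,T]$. In particular, this holds under \eqref{nu} with $\nu\le2$.
\end{theorem}

\begin{remark}
By Remark \ref{R1}, the exponent $2$ is optimal for $N\ge2$. We do not claim that {\bf H3} is optimal on the logarithmic scale.
\end{remark}

\section{Existence results: proofs}

\subsection{Preliminaries}

In this section $X=(x,y,z)\in\R^3$, $\xi=(y,z)$, and $D$ is the gradient in $X$. A point $(X,t)$ is \emph{below $u$} if $z<u(x,y,t)$. Where $D\Phi\neq0$, we set
\[
\cP\Phi:=\partial_t\Phi-\tr_\Pi D^2\Phi,\qquad \Pi:=(D\Phi)^\perp .
\]
If $\Phi=V(\xi,t)+f(x)$, then
\begin{equation}\label{sep}
\cP\Phi\le\partial_tV+2|D^2V|-f''\,\frac{|DV|^2}{(f')^2+|DV|^2}.
\end{equation}

\begin{definition}
Let $\mathcal D\subset\R^3\times[t_1,t_2]$ and $\Phi\in C(\mathcal D)$. A point $(X,t)\in\mathcal D$ is \emph{inner} if $\mathcal D$ contains all sufficiently close points $(X',t')$ with $t_1\le t'\le t$. The \emph{body} of $\Phi$ is the set $\{\Phi\ge0\}$. The \emph{edge} consists of the points of the body which are not inner. We call $\Phi$ a \emph{barrier} if
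\begin{itemize}
\item the part of the body in $\{z\ge-Z\}$ is compact for every $Z$;
\item $\Phi$ is $C^2$ near each inner zero, and at such a zero $D\Phi\ne0$ and $\cP\Phi<0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L1}
Let $u$ be a bounded solution of the equation on $[t_1,t_2]$. Consider finitely many barriers whose bodies are below $u$ at time $t_1$. Suppose that each edge point either is below $u$, or is an inner point at which one of the barriers is positive. Then all the bodies are below $u$.
\end{lemma}

\begin{proof}
Otherwise, by compactness, there is a first time $t^*>t_1$ at which a point $(X^*,t^*)$ of some body is not below $u$.

Every inner point $(X,t^*)$ at which a barrier is positive is below $u$. Indeed, for a small $\eta>0$, the points $(x,y,z+\eta,t)$ belong to the body when $t<t^*$ is close to $t^*$. Hence $z+\eta\le u(x,y,t^*)$.

It follows that $(X^*,t^*)$ is an inner zero of some barrier $\Phi$, and that $\Phi\le0$ on the graph of $u$ near this point for $t\le t^*$. Since $D\Phi\ne0$, the point is a limit of points below $u$, so it lies on the graph. Thus the restriction of $\Phi$ to the graph has a local maximum there, and $\Pi$ is the tangent plane. Along the mean curvature flow $\frac{d}{dt}X=\Delta_{\rm graph}X$, whence
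\[
0\le\Big(\frac d{dt}-\Delta_{\rm graph}\Big)\Phi=\cP\Phi
\]
at $(X^*,t^*)$. This is a contradiction.
\end{proof}

The next lemma moves a row of bridges from $\xi_1$ to $\xi_0$. It is essential that the plates need only extend slightly beyond the distance $|\xi_1-\xi_0|$ from $\xi_0$.

\begin{lemma}\label{L2}
For every $\s\in(0,\frac1{100}]$ there is $\e=\e(\s)\in(0,\frac{\s^2}{100}]$ with the following property. Let $F$ be any translate of
\begin{equation}\label{F}
\big\{x\in\R:\ \operatorname{dist}(x,2\pi\e\Z)\le\tfrac\pi2(1-\s)\e\big\}.
\end{equation}
Let $I=[x_0-2\s,x_0+2\s]$, $d=|\xi_1-\xi_0|\le2$ and $R=d+20\s$. If $u$ is a bounded solution and the sets
\[
(F\cap I)\times B(\xi_0,R)\qquad\text{and}\qquad I\times B(\xi_1,2\s)
\]
are below $u$ at time $t_0$, then $(x_0,\xi_0)$ is below $u$ at time $t_0+3\e$.
\end{lemma}

\begin{proof}
We take $t_0=0$, and $\e$ small in terms of $\s$. If $d=0$ the claim follows from {\bf F1}, so let $d>0$. Put
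\[
a=(1-\s)\e,\qquad b=(1+3\s)\e,\qquad t_*=(1+4\s)d\e\le3\e .
\]
Let $\xi(t)$, $0\le t\le t_*$, move with constant velocity from $\xi_1$ to $\xi_0$. Then
\begin{equation}\label{race}
|\xi(t)-\xi_0|+\frac t{(1-2\s)\e}\le\frac{1+4\s}{1-2\s}\,d\le d+16\s .
\end{equation}
Let $x_m$ be those centres of the intervals of $F$ which satisfy $|x_m-x_0|\le3\s/2$, in increasing order.

For $|x-x_m|<\pi a/2$ and $0\le t\le t_*$, define the \emph{plate}
\[
\Phi=R-\frac t{(1-2\s)\e}-\sqrt{\s^2+|\xi-\xi_0|^2}-a\,G\Big(\frac{x-x_m}a\Big).
\]
Its gradient vanishes only at $(x_m,\xi_0)$, where $\Phi\ge3\s$. In \eqref{sep} we have $|DV|\le1$ and $f''=-(1+(f')^2)/a$, so
\[
\cP\Phi\le-\frac1{(1-2\s)\e}+\frac2\s+\frac1a<0 .
\]
The body is compact, has no edge, and is below $u$ at $t=0$. By Lemma \ref{L1} it is below $u$. By \eqref{race}, for small $\e$ it contains the set
\begin{equation}\label{core}
\big\{|x-x_m|\le\tfrac\pi2(1-2\s)\e,\quad|\xi-\xi(t)|\le2\s\big\}.
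\end{equation}

Between consecutive centres $x_m$ and $x_{m+1}$, define the \emph{bridge}
\[
\Phi=\s-|\xi-\xi(t)|+b\,G\Big(\frac{x-x_m-\pi\e}b\Big),\qquad|x-x_m-\pi\e|\le\tfrac\pi2(1+2\s)\e .
\]
For small $\e$ the last term lies in $[0,\s]$. Hence the body is below $u$ at $t=0$, and its edge lies in the sets \eqref{core}. At a zero we have $|\xi-\xi(t)|\ge\s$ and $|DV|=1$, so
\[
\cP\Phi\le\frac1{(1+4\s)\e}+\frac2\s-\frac1b<0 .
\]
By Lemma \ref{L1}, the bodies of the bridges are below $u$.

At time $t_*$, plates and bridges together cover $[x_0-\s,x_0+\s]\times B(\xi_0,\s)$. Since $3\e<\s^2/4$, the conclusion follows from {\bf F1}.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
\emph{Step 1: the initial datum.} Define
\begin{gather*}
\s_1=\tfrac1{100},\qquad\e_j=\e(\s_j),\qquad\s_{j+1}=\tfrac1{100}\s_j\e_j,\\
t_j=3\sum_{i>j}\e_i,\qquad\gamma_j=30\sum_{i>j}\sqrt{\s_i}.
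\end{gather*}
Then $2\sqrt{t_j}\le\s_{j+1}$, so \eqref{height} holds at time $t_j$ with $r=\s_{j+1}$.

Let $F_j$ be the set \eqref{F} for $\s_j,\e_j$. Choose $b_j\in C^\infty(\R)$ with $|b_j|\le7$ and $b_j(x+\pi\e_j)=-b_j(x)$, such that $b_j=7$ within distance $\s_j\e_j=100\s_{j+1}$ of $F_j$. Choose smooth $\chi_j\ge0$, supported in $[j-\s_j,j+1+\s_{j+1}]$, with $\sum_j\chi_j\le1$ on $\R$ and equality on $[1+\s_1,\infty)$. We set
\[
u_0(x,y):=\sum_{j\ge1}\chi_j(y)\,b_j(x).
\]

\emph{Step 2: the approximating solutions.} Let $\Lambda=\sup|\varphi'|$, and fix $j_0\ge2$ with $2(\Lambda+1)\sqrt{\s_{j_0}}\le1$. For $J>j_0$, let $u_0^J$ be a smooth function equal to
\begin{itemize}
\item $u_0$ for $y\le J+\frac12$;
\item $b_J(x)$ for $J+\frac12\le y\le J+2+\s_J$;
\item $\varphi(x)$ for $y\ge J+2+2\s_J$;
\end{itemize}
and equal to a convex combination of $b_J$ and $\varphi$ in the remaining strip. Let $u^J$ be a smooth solution with this datum. Then $|u^J|\le7$, and by \eqref{height}
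\begin{equation}\label{six}
u^J(x,y,t_j)\ge6\quad\text{if } u_0^J=7\text{ on }B((x,y),\s_{j+1}).
\end{equation}
We claim that, for $j_0\le j\le J$,
\begin{align}
u^J(x,y,t_j)&\ge\varphi(x)-\gamma_j+3\sqrt{(j+2-y)_+}&&\text{if } x\in F_j,\ y\ge j+\tfrac12,\label{Pa}\\
u^J(x,y,t_j)&\ge\varphi(x)-\gamma_j&&\text{if } x\in\R,\ y\ge j+2+3\s_j.\label{Pb}
\end{align}
Let $j=J$. For $y\le J+2$, \eqref{Pa} follows from \eqref{six}. At the other points concerned, $u_0^J\ge\varphi$ on the disc of radius $\s_{J+1}$. So \eqref{height} gives $u^J\ge\varphi-(\Lambda+1)\s_{J+1}\ge\varphi-\gamma_J$.

\emph{Step 3: from $j$ to $j-1$.} Write $\s=\s_j$, and note that $t_{j-1}=t_j+3\e_j$. Fix $(x_0,y_0)$ and let $I=[x_0-2\s,x_0+2\s]$. Then
\begin{equation}\label{room}
\varphi(x_0)-\gamma_{j-1}+29\sqrt\s\le\varphi(x)-\gamma_j\qquad(x\in I).
\end{equation}
We shall apply Lemma \ref{L2} at time $t_j$, with $\xi_0=(y_0,z_0)$, $\xi_1=(y_1,z_0)$ and $R\le2$. For $(y,z)\in B(\xi_0,R)$ we have $(z-z_0)^2\le2R(y_0+R-y)$, and so
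\begin{equation}\label{disc}
z-z_0\le2\sqrt{y_0+R-y}.
\end{equation}
Observe also that the right-hand side of \eqref{Pa} is less than $6$ for $y\ge j-\frac12$.

\smallskip
\emph{Case (a): $y_0\ge j+1+30\s$.} Take
\[
z_0=\varphi(x_0)-\gamma_{j-1},\qquad y_1=\max\{y_0,\,j+2+5\s\}.
\]
The set $I\times B(\xi_1,2\s)$ is below $u^J$ by \eqref{Pb} and \eqref{room}. Since $d\le1$, the disc $B(\xi_0,R)$ lies in $\{y\ge j+10\s\}$. By \eqref{six}, the inequality in \eqref{Pa} holds for all such $y$ and all $x\in F_j$. Either $R=20\s$, or $y_0+R=j+2+25\s$. In both cases, using \eqref{disc} in the second,
\[
z-z_0\le2\sqrt{(j+2-y)_+}+10\sqrt\s\qquad\text{on } B(\xi_0,R).
\]
By \eqref{room}, $(F_j\cap I)\times B(\xi_0,R)$ is below $u^J$. Lemma \ref{L2} gives $u^J(x_0,y_0,t_{j-1})>z_0$. As $30\s\le3\s_{j-1}$, this proves \eqref{Pb} for $j-1$. It also proves \eqref{Pa} for $j-1$ in the present range of $y_0$.

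\smallskip
\emph{Case (b): $x_0\in F_{j-1}$ and $j-2\s\le y_0\le j+1+30\s$.} Take
\[
z_0=\varphi(x_0)-\gamma_{j-1}+3\sqrt{(j+1-y_0)_+},\qquad y_1=j-4\s,
\]
so that $R=y_0-j+24\s$. We have $b_{j-1}=7$ within distance $\s$ of $I$, and $z_0+2\s<6$. Hence, by \eqref{six}, $I\times B(\xi_1,2\s)$ is below $u^J$. Again by \eqref{six}, the inequality in \eqref{Pa} holds for $x\in F_j\cap I$ and all $y\ge j-\frac12$. This range contains the disc $B(\xi_0,R)$. On that disc, \eqref{disc} and the Cauchy--Schwarz inequality give
\begin{align*}
3\sqrt{(j+1-y_0)_+}+z-z_0&\le3\sqrt{2(j+1-y_0)_++y_0+R-y}\\
&\le3\sqrt{j+2-y+84\s}\\
&\le3\sqrt{(j+2-y)_+}+28\sqrt\s .
\end{align*}
By \eqref{room}, $(F_j\cap I)\times B(\xi_0,R)$ is below $u^J$. Lemma \ref{L2} gives \eqref{Pa} for $j-1$ at $(x_0,y_0)$.

\smallskip
\emph{Case (c): $x_0\in F_{j-1}$ and $j-\frac12\le y_0\le j-2\s$.} Here \eqref{Pa} for $j-1$ follows directly from \eqref{six} with index $j-1$. The claim is proved.

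\smallskip
\emph{Step 4: conclusion.} Steps 2 and 3 also apply to $-u^J$ and $-\varphi$, with the sets $F_j+\pi\e_j$. By {\bf F3}, a subsequence of $u^J$ converges to a smooth solution $u$ with datum $u_0$, and
\[
|u(x,y,t_j)-\varphi(x)|\le\gamma_j\qquad\text{for } y\ge j+3,\ j\ge j_0 .
\]
Regard $v$ as a solution in $\R^2$ independent of $y$. By {\bf F1} and {\bf F2}, we have $|v|\le1$, $|\nabla v|\le2\jb\Lambda$ and $|v(\cdot,t_j)-\varphi|\le\gamma_j$.

We now use Lemma \ref{L3} below, whose proof is independent of this section. We apply it to $(u,v)$ and to $(-u,-v)$, in the disc of centre $(x,y)$ and radius $y-j-3$. For $j$ and $y-j$ large it gives
\[
|u(x,y,t)-v(x,t)|\le C(\Lambda,T)\max\{2\gamma_j,\ 8(y-j-3)^{-3}\}\qquad(t_j\le t\le T).
\]
Letting $y\to\infty$ and then $j\to\infty$, we obtain \eqref{dir}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
We use three kinds of barriers: curved plates, bridges between them, and a solid roof behind the bridges. The edge of each will be covered by the others.

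\smallskip
\emph{Step 1: notation and constants.} Put
\[
c_0=\min\Big\{1,\frac{k-1}2\Big\},\qquad c_1=\frac{c_0}{4\pi+c_0},\qquad s_0=\frac4{c_1^2},\qquad c_*=4^{-\frac1{k-1}} .
\]
Let $K=K(k)\ge1$ be a constant to be fixed in Step 2, and set
\begin{gather*}
p_1=(1+5Ks_0)^{-\frac1{k-1}},\qquad p_2=(1+10Ks_0)^{-\frac1{k-1}},\qquad\mu=\tfrac14(p_1-p_2),\\
A=\max\big\{(2+10Ks_0)^{\frac k{k-1}},\,2/\mu\big\},\qquad\kappa=Ap_2+1,\\
\omega=\tfrac12(\mu c_*)^k,\qquad M=\big(\tfrac\pi{2\omega}\big)^2+\kappa^2+\kappa+2 .
\end{gather*}
These numbers depend only on $k$. Next, take $y_*\ge\max\{k,4\pi\}$ large in terms of $k$, and such that {\bf H2} holds for $y\ge y_*$. We write
\[
\lambda=y^k,\qquad s=ty^{k-1},\qquad Y(t)=(2s_0/t)^{\frac1{k-1}},
\]
so that $s=2s_0$ exactly when $y=Y(t)$. Fix $T\le1/M$ with $\mu c_*Y(T)\ge y_*$. Then $\omega Y^k\ge2\pi$ for $t\le T$. We work on $[\tau,T]$, with $0<\tau<T$.

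Let $\theta_m=\frac\pi2+2\pi m$ and $y_m=y_*+|\theta_m|^{1/k}$ for $m\in\Z$. We call $m$ \emph{active} at time $t$ if $|\theta_m|\le2\omega Y(t)^k$. In that case $m$ is active at all earlier times, and
\begin{equation}\label{ym}
y_m\le2\mu c_*Y(t).
\end{equation}
Only finitely many indices are active during $[\tau,T]$.

If $\theta=xy^k-\text{constant}$, then $D\theta=\lambda(1,kx/y,0)$ and
\[
D^2\theta=\frac ky\,(D\theta\otimes e_y+e_y\otimes D\theta)-k(k+1)xy^{k-2}\,e_y\otimes e_y .
\]
Let $\beta$ be the length of the projection of $D\theta$ onto a plane $\Pi$. For $|x|\le1$, $y\ge y_*$ and $|\theta|\le\pi$, we have $|D\theta|\le2\lambda$, and Young's inequality gives
\begin{equation}\label{th2}
\beta^2-Cy^{k-2}\le\tr_\Pi D^2(\theta^2)\le3\beta^2+Cy^{k-2}.
\end{equation}
Here and in Step 2, $C$ depends on $k$ but not on $K$ or $y_*$.

\smallskip
\emph{Step 2: the plates.} For $m$ active, $y\ge y_*$ and $s\le10s_0$, define
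\[
\Phi=1-\theta^2-E,\qquad\theta=xy^k-\theta_m,\qquad E=\frac s{20s_0}+e^{-\psi},
\]
where
\[
\psi=y^{2k}\big(\varrho(z)^{1-k}-y^{1-k}-Kt\big),\qquad\varrho(z)=y_m+\frac{\log(1+e^z)}A .
\]
On the body, $|\theta|<1$ and $\psi\ge0$, so $y\ge\varrho(z)$. Since $\cos1>\frac12$, we obtain
\begin{equation}\label{in}
y>y_m,\qquad|x|\le1,\qquad\sin(xy^k)\ge\tfrac12,\qquad z<Ay .
\end{equation}
We claim that on the body
\begin{equation}\label{DE}
|DE|^2+|D^2E|\le C\lambda^2e^{-\psi}+Cy^{k-2}.
\end{equation}
The term $s/(20s_0)$ contributes at most $Cy^{-2}$. The bracket in the definition of $\psi$ lies in $[0,1]$ and has bounded first and second space derivatives. Hence $|D\psi|+|D^2\psi|\le C\lambda^2$. If $\psi>y$, the term $e^{-\psi}$ therefore contributes at most $Cy^{4k}e^{-y}\le Cy^{k-2}$. If $\psi\le y$, then
\[
(y/\varrho)^{k-1}=1+Ks+\psi y^{-k-1}\le2+10Ks_0 .
\]
The choice of $A$ now gives
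\[
|\partial_z\psi|\le\frac{(k-1)\lambda}A\Big(\frac y\varrho\Big)^k\le(k-1)\lambda,\qquad|\partial_y\psi|=\frac{2k\psi}y+(k-1)\lambda\le C\lambda,
\]
and \eqref{DE} follows.

Consider a zero of $\Phi$. Since $\partial_z\Phi<0$, the gradient does not vanish. The vector $2\theta D\theta+DE$ is orthogonal to $\Pi$, so $\beta\le|DE|$ if $|\theta|\ge\frac12$. If $|\theta|<\frac12$, then $e^{-\psi}\ge\frac14$, so $\beta^2\le16\lambda^2e^{-\psi}$. By \eqref{th2} and \eqref{DE},
\[
\cP\Phi\le(C-K)\lambda^2e^{-\psi}+Cy^{k-2}-\frac{y^{k-1}}{20s_0}.
\]
We fix $K\ge C$. For $y_*$ large the right-hand side is negative. Thus the plates are barriers, with edge contained in $\{s=10s_0\}$.

\smallskip
\emph{Step 3: the bridges.} For $m$ and $m+1$ active, $y\ge y_*$ and $\theta_m\le xy^k\le\theta_{m+1}$, define
\[
\Phi=\theta^2+y^{k+1}H,\qquad\theta=xy^k-\theta_m-\pi,\qquad H=1-(\alpha-2)^2-w^3,
\]
where $\alpha=s/s_0$ and $w=(z/y-\kappa)_+$. On the body, $H\ge-\pi^2y^{-k-1}\ge-1$. Consequently
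\begin{equation}\label{br}
\tfrac12\le\alpha\le4,\qquad z\le(\kappa+2)y,\qquad y\ge c_*Y>y_*,\qquad|x|\le\mu^k\le1 .
\end{equation}
We compute $\partial_t\Phi=2(2-\alpha)\lambda^2/s_0\le3\lambda^2/s_0$, and $D\Phi=2\theta D\theta+\lambda q$ with
\[
q=\big(0,\ (k+1)H+2(k-1)\alpha(2-\alpha)+3(\kappa+w)w^2,\ -3w^2\big).
\]
Since $|D\theta\times q|\ge\lambda|q|$, whenever $q\ne0$ we have $D\Phi\neq0$ and
\[
\beta=\frac{|D\theta\times D\Phi|}{|D\Phi|}\ge\frac{\lambda|q|}{4\pi+|q|}.
\]
At a zero of $\Phi$ we have $H\le0$, so one of the following holds.
\begin{itemize}
\item $w^3\ge\frac12$ or $\alpha\le2-2^{-1/2}$. For $y_*$ large, the third or the second component of $q$, respectively, shows that $|q|\ge c_0$. Hence $\beta^2\ge c_1^2\lambda^2=4\lambda^2/s_0$.
\item $\alpha\ge2+2^{-1/2}$. Then $\partial_t\Phi\le-\lambda^2/s_0$. Moreover $q\ne0$, because its second component is negative when $w=0$.
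\end{itemize}
In either case $\partial_t\Phi-\beta^2\le-\lambda^2/s_0$. By \eqref{br}, $|D^2(y^{k+1}H)|\le C(k)y^{k-1}$. With \eqref{th2}, we obtain
\[
\cP\Phi\le-y^{2k}/s_0+C(k)y^{k-1}<0
\]
for $y_*$ large. Thus the bridges are barriers, with edge contained in $\{|\theta|=\pi\}$.

\smallskip
\emph{Step 4: the roof.} Let $\eta$ be smooth, with $\eta(y)=y$ for $y\le5^{1/(k-1)}Y(\tau)$, with $|\eta'|,|\eta''|\le1$, and with $\eta(y)\to-\infty$ as $y\to+\infty$. For $|x|<\omega$ and $y\ge Y(t)$, define
\[
\Phi=\kappa\,\eta(y)-z-Mt-G\Big(\frac{\pi x}{2\omega}\Big).
\]
In \eqref{sep} we have $-f''=(\frac\pi{2\omega})^2+(f')^2$ and $1\le|DV|^2\le1+\kappa^2$. Since $D^2V$ has rank at most one, it contributes at most $\kappa$. Hence $\cP\Phi\le-1$, and the roof is a barrier with edge contained in $\{s=2s_0\}$.

\smallskip
\emph{Step 5: the edges are covered.} At an edge point of a bridge, $xy^k=\theta_m$ for an active $m$. By \eqref{ym} and \eqref{br},
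\[
\varrho(z)\le2\mu y+\frac{(\kappa+2)y+1}A\le\Big(2\mu+p_2+\frac4A\Big)y\le p_1y .
\]
Since $s\le4s_0$, we get $\psi\ge K(5s_0-s)y^{k+1}\ge1$. So this is an inner point at which the plate $m$ is positive.

At an edge point of the roof, $y=Y$, $z\le\kappa y$ and $|xy^k|<\omega Y^k$. As $\omega Y^k\ge2\pi$, the point lies in the domain of a bridge, and $H=1$ there. It is therefore either an inner point at which that bridge is positive, or an edge point of the bridge, which we have just treated.

At an edge point of a plate, $y=5^{1/(k-1)}Y$, so $y^k\ge5Y^k$ and
\[
|x|\le\frac{2\omega Y^k+1}{5Y^k}\le\frac\omega2 .
\]
Moreover, $\psi\ge0$ gives $\varrho(z)\le p_2y$, whence $z<(\kappa-1)y$. So this is an inner point of the roof, and the roof function is at least $y-1-G(\pi/4)>0$ there.

\smallskip
\emph{Step 6: conclusion.} At time $\tau$ the bodies of the plates lie strictly under the graph of $u_0$, by \eqref{in} and {\bf H2}. The other bodies lie in $\{y\ge c_*Y(\tau)\}$.

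Let $Z>0$ exceed the height of all the bodies. Take smooth compactly supported cut-off functions $0\le\chi\le\tilde\chi\le1$. We require that $\chi=1$ on the disc of radius $c_*Y(\tau)-2$, that $\chi=0$ outside the disc of radius $c_*Y(\tau)-1$, and that $\tilde\chi=1$ on a sufficiently large disc. Then at time $\tau$ all the bodies lie strictly under the graph of
\[
u_0^{\tau,+}:=\chi u_0+Z(\tilde\chi-\chi)\in C_c^\infty(\R^2).
\]
Let $u^{\tau,+}$ be a smooth solution with this datum. By Step 5, Lemma \ref{L1} applies to $u^{\tau,+}(\cdot,t-\tau)$. The roof gives
\begin{equation}\label{fin}
u^{\tau,+}(0,y,t-\tau)\ge\kappa y-1\ge y-1\qquad\text{for } \tau\le t\le T,\quad Y(t)\le y\le Y(\tau).
\end{equation}
As $\tau\to0$ we have $Y(\tau)\to\infty$, so {\bf F3} yields a smooth solution $u^+$ with datum $u_0$ satisfying \eqref{pm}. The function $-u_0(-x,y)$ also satisfies {\bf H2}. Applying the above to it and reflecting back, we obtain $u_0^{\tau,-}$, $u^{\tau,-}$ and $u^-$.

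Finally, let $c\in[-1,1]$. By Theorem \ref{T3} and {\bf F3}, the solution with datum $a u_0^{\tau,+}+(1-a)u_0^{\tau,-}$ depends continuously on $a\in[0,1]$. By \eqref{fin} and its counterpart for $u^{\tau,-}$, for some $a$ it takes the value $c$ at $(0,Y(T),T-\tau)$. Letting $\tau\to0$, we obtain a smooth solution with datum $u_0$ and $u(0,Y(T),T)=c$.
\end{proof}

\section{Uniqueness results: proofs}

We return to $x\in\R^N$. Theorem \ref{T3} rests on the following estimate, in which only one of the two solutions needs a gradient bound.

\begin{lemma}\label{L3}
There is $C_0=C_0(N)$ with the following property. Let $R\ge1$, $l\ge1$ and $\delta>0$. Let $u,v$ be solutions of the equation on $[t_1,t_2]$ such that
\begin{align*}
|\nabla v|&\le l\jb x^2&&\text{in } B_{2R}\times(t_1,t_2],\\
u-v&\le\delta\jb x^3&&\text{on } (B_R\times\{t_1\})\cup(\partial B_R\times[t_1,t_2]).
\end{align*}
If $2\delta e^{C_0l(t_2-t_1)}\le1$, then
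\[
u-v\le h:=2\delta e^{C_0l(t-t_1)}\jb x^3\qquad\text{in } B_R\times[t_1,t_2].
\]
\end{lemma}

\begin{proof}
Set $L(x)=2l\jb x^2$, $g=h/(8L)$ and $\Gamma(w,g)=g\,G(|w|/g)$. The function $\Gamma$ is smooth for $|w|<\pi g/2$. Consider
\[
\Theta(x,x',t)=u(x,t)-v(x',t)-h(x,t)-\Gamma\big(x-x',g(x,t)\big)
\]
for $x\in B_R$, $t\in[t_1,t_2]$ and $|x-x'|<\pi g/2$. It suffices to show that $\Theta\le0$.

Since $\pi g/2\le\jb x/10$, we have $x'\in B_{2R}$, and $|\nabla v|\le L(x)$ on the segment from $x$ to $x'$. Hence, if $t=t_1$ or $|x|=R$,
\[
\Theta\le\frac h2+\frac\pi2Lg-h<0 .
\]
Also $\Theta\to-\infty$ as $|x-x'|\to\pi g/2$. If $\sup\Theta>0$, the supremum is therefore attained at a point with $|x|<R$ and $t>t_1$. We compute at this point, and $C$ denotes constants depending only on $N$.

Let $w=x-x'$, $\theta=|w|/g$, $p=\nabla u(x,t)$ and $q=\nabla v(x',t)$. Then $q=D_w\Gamma$, so $\tan\theta=|q|\le L$. As $0\le G(\theta)\le\theta\tan\theta$,
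\[
g\,|\partial_g\Gamma|=g\,\big(\theta\tan\theta-G(\theta)\big)\le\frac\pi2Lg\le\frac h4 .
\]
Using $|\nabla h|\le3h/\jb x$ and $|\nabla g|\le g/\jb x$, we obtain
\begin{gather}
|p-q|=|\nabla h+\partial_g\Gamma\,\nabla g|\le\frac{4h}{\jb x},\label{pq}\\
\partial_tu-\partial_tv\ge C_0l\,(h+g\,\partial_g\Gamma)\ge\tfrac12C_0lh.\label{dt}
\end{gather}

The matrix of coefficients of the equation is $S(\nabla u)^2$, where
\[
S(p)=\mathrm{Id}-\frac{p\otimes p}{\jb p(1+\jb p)},\qquad|S|\le1,\qquad|DS(p)|\le\frac C{\jb p}.
\]
By the mean value theorem if $|p-q|\le\jb q/2$, and by boundedness otherwise,
\begin{equation}\label{S}
|S(p)-S(q)|\le C\,\frac{|p-q|}{\jb q}.
\end{equation}
The Hessian of $G(|\cdot|)$ at $w/g$ has norm $1+\tan^2\theta=\jb q^2$. Hence the second derivative of $\Gamma$ in a direction $(\dot w,\dot g)$ is at most $g^{-1}\jb q^2\,|\dot w-\dot g\,w/g|^2$.

Let $a_i=S(p)e_i$ and $b_i=S(q)e_i$. The second derivative of $\Theta$ in the direction $(a_i,b_i)$ is nonpositive. Since $|D^2h|+|\partial_g\Gamma||D^2g|\le Ch$, we infer from \eqref{pq} and \eqref{S} that
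\begin{align*}
D^2u(a_i,a_i)-D^2v(b_i,b_i)&\le Ch+\frac{\jb q^2}g\Big(|a_i-b_i|+\frac\pi2|\nabla g|\Big)^2\\
&\le Ch+\frac{Ch^2}{g\jb x^2}+\frac{CL^2g}{\jb x^2}\le Clh .
\end{align*}
Summing over $i$ gives $\partial_tu-\partial_tv\le Clh$. This contradicts \eqref{dt} if $C_0>2C$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Let $v$ be the solution given by {\bf F2}, and let $u$ be any solution on $[0,T]$. By \eqref{height}, \eqref{grad} and {\bf H3}, there is $C_1=C_1(N,T)\ge1$ such that
\begin{equation}\label{ap}
|u-v|+|\nabla v|\le C_1\,\ell(|x|+C_1)\,\jb x^2\qquad\text{in }\R^N\times(0,T].
\end{equation}
Put
\[
R_j=\exp(2^j),\qquad l_j=C_1\ell(R_{j+1}),\qquad\tau_j=\frac{2^j}{4C_0l_j},
\]
so that $R_{j+1}=R_j^2$ and $e^{C_0l_j\tau_j}=R_j^{1/4}$. Since $\ell$ is nondecreasing,
\[
\int_{R_{j+1}}^{R_{j+2}}\frac{dr}{r\ell(r)}\le\frac{2^{j+1}}{\ell(R_{j+1})},
\]
and {\bf H3} gives $\sum_j\tau_j=\infty$. The indices with $l_j>4^j$ contribute a finite amount, so the sum over $\mathcal J=\{j:\ l_j\le4^j\}$ also diverges.

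Fix a large integer $i$. We split $[0,T]$ into finitely many consecutive closed intervals $I_j$ of length at most $\tau_j$. They are labelled by distinct indices $j\in\mathcal J$, $j\ge i$, which decrease as time increases. We claim that
\begin{equation}\label{it}
u-v\le R_j^{-1/2}\jb x^3\qquad\text{in } B_{R_j}\times I_j .
\end{equation}
At the initial time of $I_j$ we have $u-v\le R_j^{-1}\jb x^3$ in $B_{R_j}$. For the first interval this holds because $u=v$ at $t=0$. For the others it follows from \eqref{it} on the preceding interval, whose index is at least $j+1$.

By \eqref{ap}, we also have $|\nabla v|\le l_j\jb x^2$ in $B_{2R_j}$, and $u-v\le4^jR_j^{-1}\jb x^3$ on $\partial B_{R_j}$. For $i$ large, $2\cdot4^jR_j^{-3/4}\le R_j^{-1/2}\le1$. So Lemma \ref{L3}, with $l=l_j$ and $\delta=4^j/R_j$, gives \eqref{it}.

Thus $u-v\le R_i^{-1/2}\jb x^3$ in $B_{R_i}\times[0,T]$. Letting $i\to\infty$ we get $u\le v$. The same argument for $-u$ and $-v$ gives $u=v$.
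\end{proof}

\begin{thebibliography}{99}

\bibitem{BBBL} G. Barles, S. Biton, M. Bourgoing, O. Ley, \emph{Uniqueness results for quasilinear parabolic equations through viscosity solutions' methods}, Calc. Var. Partial Differential Equations {\bf 18} (2003).

\bibitem{BBL1} G. Barles, S. Biton, O. Ley, \emph{A geometrical approach to the study of unbounded solutions of quasilinear parabolic equations}, Arch. Ration. Mech. Anal. {\bf 162} (2002).

\bibitem{BBL2} G. Barles, S. Biton, O. Ley, \emph{Uniqueness for parabolic equations without growth condition and applications to the mean curvature flow in $\R^2$}, J. Differential Equations {\bf 187} (2003).

\bibitem{BCaL} S. Biton, P. Cardaliaguet, O. Ley, \emph{Nonfattening condition for the generalized evolution by mean curvature and applications}, Interfaces Free Bound. {\bf 10} (2008).

\bibitem{BChL} S. Biton, E. Chasseigne, O. Ley, \emph{Uniqueness without growth condition for the mean curvature equation with radial initial data}, Comm. Partial Differential Equations {\bf 28} (2003).

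\bibitem{CY} B.-L. Chen, L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. {\bf 15} (2007).

\bibitem{CK} K.-S. Chou, Y.-C. Kwong, \emph{On quasilinear parabolic equations which admit global solutions for initial data with unrestricted growth}, Calc. Var. Partial Differential Equations {\bf 12} (2001).

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Sharp estimates for mean curvature flow of graphs}, J. Reine Angew. Math. {\bf 574} (2004).

\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. {\bf 27} (1992).

\bibitem{DS} P. Daskalopoulos, M. S\'aez, \emph{Uniqueness of entire graphs evolving by mean curvature flow}, J. Reine Angew. Math. {\bf 796} (2023).

\bibitem{EH} K. Ecker, G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. {\bf 105} (1991).

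\bibitem{GMP} G. Grillo, M. Muratori, F. Punzo, \emph{Conditions at infinity for the inhomogeneous filtration equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 31} (2014).

\bibitem{Il} T. Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. {\bf 41} (1992).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Ng} X. H. Nguyen, \emph{Translating tridents}, Comm. Partial Differential Equations {\bf 34} (2009).

\bibitem{Pu} F. Punzo, \emph{On the Cauchy problem for nonlinear parabolic equations with variable density}, J. Evol. Equ. {\bf 9} (2009).

\bibitem{PS} F. Punzo, M. Strani, \emph{Dirichlet boundary conditions for degenerate and singular nonlinear parabolic equations}, arXiv preprint, December 2014.

\bibitem{Ta} S. T\"acklind, \emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique}, Nova Acta Soc. Sci. Upsal. (4) {\bf 10} (1936).

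\end{thebibliography}

\end{document}
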